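\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}

\title[Band matrices and reflection positivity]{Characteristic polynomials of random band matrices and reflection positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider averaged products of characteristic polynomials of Gaussian band matrices of width $W$ on a $d$-dimensional torus of side $L$. For Hermitian matrices at the centre of the spectrum we locate the transition to GUE behaviour in every dimension. When $d\geq3$, correlations of all even orders approach their GUE limits as $W\to\infty$, uniformly in $L\gg W$, with no upper bound on the volume. When $d=2$ the same is true for $\log L\ll W^2$, whereas the two-point function becomes trivial for $\log L\gg W^2$. For $d\geq 3$ and a large \emph{fixed} $W$, the infinite volume limit is exactly a sine kernel, for almost every variance profile in an explicit family. For non-Hermitian band matrices we obtain, at the origin, the Painlev\'e V limit found by Dea\~no and Simm in the Ginibre ensemble. We apply the duality between matrix size and number of determinants at every lattice site, and control the dual model by reflection positivity, although its weight may change sign.
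\end{abstract}

\maketitle

\section{Introduction and results}
This paper is about the normalized correlation functions
\begin{equation}\label{R}
R_N(\vec\xi\,):=\frac{\E\left(\prod_{a=1}^{2k}\det(H-\xi_a/N)\right)}{\E\left(\det(H)^{2k}\right)},\qquad \vec\xi\in\C^{2k},
\end{equation}
of a \emph{random band matrix} $H$. The rows of $H$ are labelled by the torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$, where $L\geq4$ is even, and $N=L^d$. The matrix is Hermitian, with centred Gaussian entries satisfying
\[
\E(H_{xy}H_{uv})=\delta_{xv}\delta_{yu}S(x-y).
\]
The standard variance profile \cite{DPS,S14} is $S=Y_W$, where $Y_\ell:=(1-\ell^2\Delta)^{-1}$, $\Delta$ is the lattice Laplacian and $W\geq1$ is the band width. We identify convolution operators with their kernels.

The constant profile $S=1/N$ gives the GUE. In that case Br\'ezin and Hikami \cite{BH} found the limit of \eqref{R}. It can be written as the Harish-Chandra Itzykson Zuber integral
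\begin{equation}\label{Fk}
F_k(\vec\xi\,)=\int_{U(2k)}e^{i\Tr(\mathrm{diag}(\vec\xi\,)U\sigma U^\dagger)}\,d\mu(U),\qquad \sigma=\mathrm{diag}(I_k,-I_k),
\end{equation}
with $\mu$ the Haar probability measure. In particular $F_1(\vec\xi\,)=\sin(\xi_1-\xi_2)/(\xi_1-\xi_2)$.

A central conjecture on band matrices is that for $d\geq3$ the local statistics are those of the GUE once $W$ exceeds a constant, however large $L$ is, and that this fails for $d\leq2$. Spencer \cite{Sp} explained how this should be visible in \eqref{R}. The average of two determinants is dual to a spin system with the symmetry of the classical Heisenberg model, and long range order in that system should produce the sine kernel.

This picture has been confirmed in dimension one, for $k=1$ and all bulk energies. T.~Shcherbina \cite{S14} proved the sine kernel limit for $W^2\geq L^{1+\theta}$, M.~and T.~Shcherbina \cite{SS17} treated the other side of the transition, and the window $L\asymp W^2$ is described in \cite{S20}. One-dimensional non-Hermitian matrices are studied in \cite{SS25}. For the eigenvalues themselves, universality has been proved for $W\geq L^{1/2+\theta}$ when $d=1$ \cite{YY} and for $W\geq L^{\theta}$ when $d\geq2$ \cite{DYYY2,DYYY3}. Results at fixed $W$ in $d=3$ include the smoothness of the density of states \cite{DPS}, and there is an ordered phase in a related supersymmetric model \cite{DSZ}. We know of no earlier proof of a sine kernel limit for band matrices that is uniform in the volume.

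Our starting point is the treatment of the complex Ginibre ensemble by Dea\~no and Simm \cite{DS}. They express $\E|\det(G-z)|^{2k}$ as the average of $\det(|z|^2+QQ^\dagger)^N$ over a Gaussian matrix $Q$ of size $k$ (an identity going back to \cite{NK,FR}), and read asymptotics off this small model. They also identify the bulk correlations with an integral over $U(k)$, and reduce its two-block case to Painlev\'e V. For a band matrix the same duality gives one small matrix per lattice site, and the $N$-th power becomes a product over $\Lambda$. The group integral emerges when these small matrices line up across the torus. We show that this is decided by the size of
\begin{equation}\label{eta}
\eta:=\frac{4}{W^2N}\sum_{p\neq0}\frac1{\eps(p)}\asymp
\begin{cases}L/W^2,&d=1,\\ (\log L)/W^2,&d=2,\\ 1/W^2,&d\geq3,\end{cases}
\end{equation}
where $\eps(p)=\sum_{j=1}^d(2-2\cos p_j)$, $p\in\frac{2\pi}{L}\Lambda$, is the symbol of $-\Delta$.

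We allow every profile of the form
\begin{equation}\label{profile}
S=\int Y_\ell\,d\nu(\ell),\qquad \nu\text{ a probability measure on }[W/2,W].
\end{equation}
The integers $d$ and $k$ are fixed, and limits are taken along arbitrary sequences $(L,W,\nu)$.

\subsection{Hermitian band matrices: the transition}
\begin{theorem}\label{th:main}
The following limits hold uniformly for $\vec\xi$ in compact sets.
\begin{enumerate}
\item[(i)] If $\eta\to0$ and $L/W\to\infty$, then $R_N(\vec\xi\,)\to F_k(\vec\xi\,)$ for every $k\in\mathbb N$.
\item[(ii)] If $\eta\to\infty$ and $k=1$, then $R_N(\vec\xi\,)\to1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Given in Sections \ref{se:ordered} and \ref{se:disordered}.
\end{proof}

For $d\geq3$, part (i) says that for each compact set and each $\delta>0$ there is a $W_0$ such that $|R_N-F_k|\leq\delta$ on that set for all $W\geq W_0$ and \emph{all} $L\geq W_0W$. For $d=2$ the theorem places the transition at $\log L\asymp W^2$. For $d=1$ it recovers the threshold of \cite{S14,SS17} at zero energy, and extends the GUE side to every $k$.

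\subsection{Hermitian band matrices: fixed band width}
When $W$ stays fixed, the density in the sine kernel is expected to be renormalized. The next result shows that, for a generic profile, this is the only effect.

\begin{theorem}\label{th:fixed}
Let $d\geq3$ and $k=1$. There are constants $W_0$ and $C$, depending only on $d$, with the following property. Fix $W\geq W_0$ and distinct numbers $\ell_1,\ell_2,\ldots\in[W/2,W)$, and let
\begin{equation}\label{generic}
S=\frac{Y_W+\sum_j\theta_jY_{\ell_j}}{1+\sum_j\theta_j},\qquad \theta\in\prod_{j\geq1}[0,2^{-j}].
\end{equation}
For almost every $\theta$, with respect to the product of uniform measures, there are numbers $m_L>0$ with $\limsup_{L}|m_L-1|\leq C/W$ such that, uniformly on compact sets,
\[
R_N(\xi_1,\xi_2)=\frac{\sin(m_L(\xi_1-\xi_2))}{m_L(\xi_1-\xi_2)}+o(1),\qquad L\to\infty .
\]
\end{theorem}
\begin{proof}
Given in Section \ref{se:fixed}.
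\end{proof}

\subsection{Non-Hermitian band matrices and Painlev\'e V}
Let $G$ have independent centred complex Gaussian entries, with $\E G_{xy}^2=0$ and $\E|G_{xy}|^2=S(x-y)$.

\begin{theorem}\label{th:nonherm}
Suppose that $N\to\infty$ and $\eta\to0$. Let $u$, $v$, $s$ be diagonal $k\times k$ matrices with complex entries $u_a$, $v_a$, $s_a$. Uniformly on compact sets,
\begin{equation}\label{nh1}
\frac{\E\left(\prod_{a=1}^k\det(G-u_a/\sqrt N)\det(G^\dagger-\overline{v_a}/\sqrt N)\right)}{\E|\det G|^{2k}}\to\int_{U(k)}e^{\Tr(UuU^\dagger\overline v)}\,d\mu(U).
\end{equation}
Moreover, for every fixed $|z|<1$,
\begin{equation}\label{nh2}
\frac{\E\left(\prod_{a=1}^k\det\left((G-z)(G-z)^\dagger+s_a^2/N^2\right)\right)}{\E|\det(G-z)|^{2k}}\to\int_{U(k)}e^{\sqrt{1-|z|^2}\,\Tr(s(U+U^\dagger))}\,d\mu(U).
\end{equation}
\end{theorem}
\begin{proof}
Given in Section \ref{se:nonherm}.
\end{proof}

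The limit in \eqref{nh1} is the Ginibre limit of \cite{DS}, and the one in \eqref{nh2} is the hard edge partition function of Leutwyler and Smilga \cite{LS}.

To merge the points into two groups, let $k_1\geq k_2$ and let $F_{k_1,k_2}$ be the distribution function of the top eigenvalue of a $k_2\times k_2$ complex Wishart matrix with $k_1$ degrees of freedom. It is a Painlev\'e V tau function \cite{TW}. With $\mathsf G$ the Barnes function, put
\[
\Psi_{k_1,k_2}(x)=\frac{\mathsf G(1+k_1+k_2)}{\mathsf G(1+k_1)\mathsf G(1+k_2)}\,x^{-k_1k_2}F_{k_1,k_2}(x),
\]
which extends to an entire function.

\begin{corollary}
Under the hypotheses of Theorem \ref{th:nonherm},
\[
\frac{\E\left(|\det(G-u_1/\sqrt N)|^{2k_1}|\det(G-u_2/\sqrt N)|^{2k_2}\right)}{\E|\det G|^{2k_1+2k_2}}\to e^{k_1|u_1|^2+k_2|u_2|^2}\,\Psi_{k_1,k_2}(|u_1-u_2|^2).
\]
Under those of Theorem \ref{th:main}(i),
\[
\frac{\E\left(\det(H-\xi_1/N)^k\det(H-\xi_2/N)^k\right)}{\E\left(\det(H)^{2k}\right)}\to e^{ik(\xi_1-\xi_2)}\,\Psi_{k,k}(2i(\xi_1-\xi_2)).
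\]
\end{corollary}
\begin{proof}
Let $A$ and $B$ be diagonal, with entries $a_1,a_2$ and $b_1,b_2$ repeated $k_1$ and $k_2$ times. The computation in \cite[Section 4]{DS} gives
\[
\int e^{\Tr(UAU^\dagger B)}d\mu(U)=e^{k_1a_1b_1+k_2a_2b_2}\,\Psi_{k_1,k_2}((a_1-a_2)(b_1-b_2)).
\]
Apply this to \eqref{nh1} and \eqref{Fk}.
\end{proof}

\begin{remark}
Apart from \eqref{nh2}, our results concern the centre of the spectrum. At a non-zero energy the Hermitian dual weight is complex, our argument does not apply, and the problem remains open. Also, \eqref{R} is an expectation in the ensemble tilted by $\det(H)^{2k}$. We make no claim about eigenvalues or eigenvectors of a typical $H$.
\end{remark}

\begin{remark}
Infrared bounds and chessboard estimates come from \cite{FSS,FILS}. Salmhofer and Seiler \cite{SaSe} combined an infrared bound with a Schwinger--Dyson identity to prove long range order in strongly coupled gauge theory, without a positive spin measure, and we borrow that idea. Long range order alone does not identify the limit of \eqref{R}. We prove a matching lower bound (Proposition \ref{prop:lower}, a relative of the monotonicity results in \cite{LT}), and use both bounds in the presence of a source. This gives a closed system of differential equations for the limit.
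\end{remark}

The results are collected in the following table.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
Model&Regime&Order&Limit\\\hline
Hermitian&$\eta\to0$, $L\gg W$&all $k$&GUE\\
Hermitian&$\eta\to\infty$&$k=1$&$1$\\
Hermitian, generic $S$&$d\geq3$, $W$ large and fixed&$k=1$&sine kernel\\
Non-Hermitian&$\eta\to0$, $N\to\infty$&all $k$&Ginibre\\\hline
\end{tabular}
\end{center}

Section \ref{se:dual} derives the dualities. Section \ref{se:rp} contains the estimates for lattice models with signed weights. The Hermitian theorems are proved in Section \ref{se:herm} and the non-Hermitian one in Section \ref{se:nonherm}.

\section{Duality on the lattice}\label{se:dual}
We write $\hat f(p)=\sum_yf(y)e^{ip\cdot y}$. The profile \eqref{profile} has positive entries and satisfies
\begin{equation}\label{Shat}
(1+W^2\eps(p))^{-1}\leq\hat S(p)\leq(1+W^2\eps(p)/4)^{-1}.
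\end{equation}
Given a real Euclidean space $\mathcal E$, the \emph{Gaussian field with values in $\mathcal E$} is the centred Gaussian family $(\phi_x)_{x\in\Lambda}$ whose coordinates in an orthonormal basis are independent, each with covariance $S(x-y)$. Since $\hat S(0)=1$, the mean $M=N^{-1}\sum_x\phi_x$ has covariance $N^{-1}I$ and is independent of $(\phi_x-M)_x$.

We call the field $X$ when $\mathcal E$ consists of the $2k\times2k$ Hermitian matrices with inner product $\Tr(AB)$. We call it $Q$ when $\mathcal E=\C^{k\times k}$ with inner product $2\operatorname{Re}\Tr(AB^\dagger)$.

\begin{proposition}\label{prop:dual}
If $t\in\C^{2k\times2k}$ has eigenvalues $t_a$, then
\begin{equation}\label{dualH}
\E\prod_{a=1}^{2k}\det(iH+t_a)=\E\prod_{x\in\Lambda}\det(X_x+t).
\end{equation}
If $A,B,s$ are diagonal $k\times k$ matrices, then
\begin{equation}\label{dualG}
\E\prod_{a=1}^k\det\begin{pmatrix}G-A_a&-s_a\\ s_a&G^\dagger-B_a\end{pmatrix}
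=\E\prod_{x\in\Lambda}\det\begin{pmatrix}A&Q_x+s\\-Q_x^\dagger-s&B\end{pmatrix}.
\end{equation}
Both identities hold for any positive semidefinite $S$ with non-negative entries.
\end{proposition}

For $S=1/N$ all the $Q_x$ coincide, and \eqref{dualG} with $A=zI$, $B=\bar zI$, $s=0$ is the duality of \cite[Proposition 3.1]{DS}. Such identities are usually derived by Grassmann integration, as in \cite{S14,SS25}. We use the heat equation method, cf.\ \cite{Gr}.

\begin{proof}
Let $\partial_{\alpha\beta}$ denote differentiation in the $(\alpha,\beta)$ entry of a matrix. Exchanging two columns shows that $\partial_{\alpha\beta}\partial_{\gamma\delta}\det=-\partial_{\alpha\delta}\partial_{\gamma\beta}\det$. For the polynomial $P(H,V)=\det(iH\otimes I_{2k}+\bigoplus_xV_x)$ this gives
\[
\frac{\partial^2P}{\partial H_{xy}\partial H_{yx}}=\sum_{a,b}\frac{\partial^2P}{\partial(V_x)_{ab}\partial(V_y)_{ba}}.
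\]
Multiply by $\frac12S(x-y)$ and sum, and write the result as $\mathcal L_HP=\mathcal L_VP$. The two operators commute, so $e^{\mathcal L_H}P=e^{\mathcal L_V}P$. By Wick's formula, the two sides evaluated at $H=0$, $V_x=t$ are the two sides of \eqref{dualH}.

For \eqref{dualG} take
\[
P=\det\begin{pmatrix}G\otimes I_k-I_N\otimes A&-\bigoplus_xV_x\\ \bigoplus_xV'_x&G'\otimes I_k-I_N\otimes B\end{pmatrix}.
\]
The same rule gives $\partial^2P/\partial G_{xy}\partial G'_{yx}=\sum_{a,b}\partial^2P/\partial(V_x)_{ab}\partial(V'_y)_{ba}$. Sum against $S(x-y)$, exponentiate, and evaluate at $G=G'=0$, $V_x=V_x'=s$.
\end{proof}

\begin{lemma}\label{lem:per}
We have $\E(\det(H)^{2k})\geq e^{-kN}$.
\end{lemma}
\begin{proof}
By Jensen's inequality we may take $k=1$. The projection of $\det H$ onto the $N$-th Wiener chaos is $\sum_\pi\mathrm{sgn}(\pi)\,{:}\prod_xH_{x\pi(x)}{:}$. These Wick monomials are orthogonal, with squared norms $\prod_xS(x-\pi(x))$. Hence $\E(\det(H)^2)\geq\operatorname{per}S$.

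Next, $\operatorname{per}S=\E|\prod_xQ_x|^2$ for the scalar field $Q$. Given the differences $Q_x-M$, the product is a monic polynomial of degree $N$ in $M$. The powers of $M$ are orthogonal, so $\operatorname{per}S\geq\E|M|^{2N}=N!/N^N\geq e^{-N}$. (This is van der Waerden's bound for a positive semidefinite matrix.)
\end{proof}

\section{Reflection positivity with signed weights}\label{se:rp}
In this section $\phi$ is the Gaussian field with values in a space $\mathcal E$ of dimension $n$. All functions of $\phi$ are measurable and of at most polynomial growth.

\subsection{Chessboard estimates}
Consider a reflection $\vartheta$ of one coordinate of $\Lambda$ that fixes no site, such as $x_1\mapsto1-x_1$. It exchanges two halves $\Lambda_\pm$ of the torus. We call an even function $F$ on $\Lambda$ \emph{reflection positive} if the matrix $(F(x-\vartheta y))_{x,y\in\Lambda_+}$ is positive semidefinite for each such $\vartheta$.

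\begin{lemma}\label{lem:structure}
The kernels $\Delta$ and $Y_\ell$, $\ell>0$, are reflection positive. If $\nu$ has finite support, then
\begin{equation}\label{Sinv}
S^{-1}=-J\Delta+c-K,
\end{equation}
where $J\geq W^2/4$, $c\leq4J/W^2$, the kernel $K$ is a non-negative combination of kernels $Y_\ell$, and $1\leq c-K\leq c$ as operators.
\end{lemma}
\begin{proof}
The matrix $P=(\Delta(x-\vartheta y))$ is diagonal and non-negative. Let $A$ be the restriction of $1-\ell^2\Delta$ to $\Lambda_+$. On functions that are even or odd under $\vartheta$, the operator $1-\ell^2\Delta$ acts as $A\mp\ell^2P>0$. Thus
\[
(Y_\ell(x-\vartheta y))=\tfrac12\left((A-\ell^2P)^{-1}-(A+\ell^2P)^{-1}\right)\geq0 .
\]
The rational function $\int(1+\ell^2\eps)^{-1}d\nu(\ell)$ of $\eps$ decreases between consecutive poles. Its zeros $-\kappa_j$ are therefore simple and negative, and its reciprocal equals $J\eps+c-\sum_ja_j/(\eps+\kappa_j)$ with $a_j>0$. Expanding at infinity gives $J^{-1}=\int\ell^{-2}d\nu$ and $c=J^2\int\ell^{-4}d\nu\leq4J/W^2$. Finally, $c-\sum_ja_j/(\eps+\kappa_j)$ increases from $1$ to $c$ on $[0,\infty)$.
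\end{proof}

At fixed $L$, all the inequalities in this section are preserved by weak limits in $\nu$. We may therefore assume \eqref{Sinv} when proving them. For the same reason, the off-diagonal entries of $S^{-1}$ are non-positive for every $\nu$.

Put $\phi^+_x=\phi_x$ and $\phi^-_x=\phi_{\vartheta x}$ for $x\in\Lambda_+$. The density of $\phi$ has the form $g(\phi^+)g(\phi^-)e^{\langle\phi^+,B\phi^-\rangle}$, where $B=(-S^{-1}(x-\vartheta y))\geq0$ by the lemma. The exponential of a positive semidefinite bilinear form is a positive semidefinite kernel. Hence
\begin{equation}\label{form}
(F,F')\mapsto\E\left(F(\phi^+)F'(\phi^-)\right)
\end{equation}
is a positive semidefinite form on real functions. In particular, for real $f$ of any sign we can define
\[
\|f\|:=\Big(\E\prod_xf(\phi_x)\Big)^{1/N}\geq0.
\]
The chessboard estimate (\cite[Section 4]{FILS}; see also \cite[Theorem 5.8]{Bis}) states that positivity of \eqref{form} for all $\vartheta$ implies, for real functions $f_x$,
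\begin{equation}\label{chess}
\Big|\E\prod_xf_x(\phi_x)\Big|\leq\prod_x\|f_x\| .
\end{equation}

\begin{lemma}\label{lem:norm}
(a) If $|f(\phi)|\leq(1+|\phi|)^r$, then $\|f\|\leq C(r,n)$.

(b) If $f$ is fixed and $0\leq f(\phi)\leq\gamma e^{|\phi|^2/2}$, then $\limsup\|f\|\leq\gamma$ as $N\to\infty$ and $\eta\to0$.
\end{lemma}
\begin{proof}
(a) We have $|f|\leq Ce^{|\phi|^2/4}$, and $\E e^{\sum_x|\phi_x|^2/4}\leq2^{nN/2}$ because $S\leq1$.

(b) Use the bound on $f$ at all sites but one. The remaining quadratic form $S^{-1}-1$ does not involve $M$. Integrating first over $M$ and then over the other Fourier modes gives
\[
\|f\|^N\leq\gamma^{N-1}\Big(\frac N{2\pi}\Big)^{n/2}\int_{\mathcal E} f(\phi)e^{-|\phi|^2/2}d\phi\ \prod_{p\neq0}(1-\hat S(p))^{-n/2}.
\]
By \eqref{Shat}, $(1-\hat S)^{-1}\leq1+4/(W^2\eps)$, so the last product is at most $e^{nN\eta/2}$.
\end{proof}

\subsection{Two-sided control of the non-constant modes}
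Let $w$ be a real polynomial on $\mathcal E$ and let $e\in\mathcal E$ be a unit vector. Write $\partial_{x,e}$ for the derivative in $\phi_x$ along $e$, and set
\begin{equation}\label{T}
\begin{gathered}
\mathcal W=\prod_xw(\phi_x),\qquad Z=\E\mathcal W\geq0,\qquad \Gamma(y)=\E\left(\langle\phi_0,e\rangle\langle\phi_y,e\rangle\mathcal W\right),\\
T(y)=\E\left(\partial_{0,e}\partial_{y,e}\mathcal W\right),\qquad \overline T=\frac1N\sum_yT(y).
\end{gathered}
\end{equation}
The functions $\Gamma$ and $T$ are even in each coordinate.

\begin{proposition}\label{prop:IR}
For $p\neq0$, both $\hat\Gamma(p)$ and $\hat S(p)\hat T(p)$ are at most $4Z/(W^2\eps(p))$.
\end{proposition}
\begin{proof}
We check that the Gaussian domination argument of \cite{FSS,FILS} does not need $w\geq0$. For $h:\Lambda\to\mathcal E$ let
\[
\mathcal Z(h)=\int\mathcal W(\phi)\exp\Big(\frac J2\langle\phi+h,\Delta(\phi+h)\rangle-\frac12\langle\phi,(c-K)\phi\rangle\Big)d\phi .
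\]
This depends only on $\nabla h$, and tends to $0$ as $\nabla h\to\infty$ because $c-K\geq1$. So $|\mathcal Z|$ attains its maximum, which we may suppose to be positive. Choose a maximizer $h$ with the fewest edges on which $\nabla h\neq0$.

Suppose such an edge exists, and take $\vartheta$ exchanging its endpoints. The part of the exponent that couples the two halves is a positive semidefinite bilinear form in the pair $(\phi+h,\phi)$. The Cauchy--Schwarz inequality gives $\mathcal Z(h)^2\leq\mathcal Z(h_+)\mathcal Z(h_-)$, where $h_\pm$ is the $\vartheta$-symmetric function equal to $h$ on $\Lambda_\pm$. Both $h_\pm$ are then maximizers, and one of them has fewer such ed than $h$. This contradiction shows that $|\mathcal Z(h)|\leq\mathcal Z(0)$ for all $h$.

Expanding to second order in $h$ gives $J\,\E(\langle\phi,\Delta h\rangle^2\mathcal W)\leq\langle h,-\Delta h\rangle Z$. The choice $h_x=\cos(p\cdot x)e$ yields $\hat\Gamma(p)\leq Z/(J\eps(p))$, which implies the first bound. Two Gaussian integrations by parts give $\hat\Gamma=\hat SZ+\hat S^2\hat T$. Hence
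\[
\hat S\hat T\leq Z\,\frac{\hat S^{-1}-J\eps}{J\eps}\leq\frac{cZ}{J\eps}\leq\frac{4Z}{W^2\eps}.\qedhere
\]
\end{proof}

When $w$ changes sign, $\hat\Gamma$ is not a variance and need not be positive. The next result replaces that missing positivity.

\begin{proposition}\label{prop:lower}
Let $\tau=\max_y|T(y)|$. Then $\overline T\geq-\tau/L$, and for every $\ell>0$,
\[
\sum_yY_\ell(y)T(y)\geq\overline T-8\tau\Big(\frac1L+\frac1\ell\Big).
\]
\end{proposition}
\begin{proof}
Say that a real sequence $c_1,\ldots,c_{L-1}$ is a \emph{moment sequence} if the Hankel matrix $(c_{i+j-1})_{i,j=1}^{L/2}$ is positive semidefinite. A non-negative polynomial on $\mathbb R$ is a sum of squares. Therefore a moment sequence satisfies
\begin{equation}\label{sos}
\sum_{j=1}^{L-1}a_jc_j\geq0\quad\text{whenever}\quad\sum_{j=1}^{L-1}a_j\lambda^{j-1}\geq0\text{ for all }\lambda\in\mathbb R .
\end{equation}
Since $L$ is even, we may take $a_j=1$, so its sum is non-negative. By the Schur product theorem, a termwise product of moment sequences is a moment sequence.

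The function $T$ is reflection positive, because $T(x-\vartheta y)$ is the Gram matrix of the functions $\partial_{x,e}\prod_{u\in\Lambda_+}w(\phi_u)$ for the form \eqref{form}. Write $y=(j,y')$, and let $T(j,q)$ and $Y_\ell(j,q)$ be the Fourier transforms in $y'$, which are real. Test reflection positivity for $x_1\mapsto1-x_1$ on functions $a_{x_1}e^{iq\cdot x'}$. This shows that both transforms are moment sequences in $j$, for every $q$.

Put $c_j=L^{1-d}T(j,0)$ and $s_j=Y_\ell(j,0)$. Then $|c_j|\leq\tau$, and
\[
\overline T=\frac1L\sum_{j=0}^{L-1}c_j\geq\frac{c_0}L\geq-\frac\tau L .
\]
The sequence $s_j$ is the one-dimensional version of $Y_\ell$. It has sum $1$ and is proportional to $\cosh(a(L/2-j))$ on $0\leq j\leq L$, for some $a>0$. Also
\[
\frac1L\leq s_0\leq\frac1L+\frac1\pi\int_0^\pi\frac{dp}{1+\ell^2(2-2\cos p)}\leq\frac1L+\frac1\ell .
\]
Apply Parseval's identity in $y'$ to the terms with $j\neq0$. Each $q\neq0$ contributes the sum of a moment sequence, and may be dropped. The plane $j=0$ contributes at least $-\tau s_0$. Thus
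\begin{equation}\label{oned}
\sum_yY_\ell(y)T(y)-\overline T\geq\sum_{j=1}^{L-1}\Big(s_j-\frac1L\Big)c_j-2\tau s_0 .
\end{equation}

Let $P(\lambda)=\sum_{j=1}^{L-1}(s_j-1/L)\lambda^{j-1}$. We claim that $P(\lambda)+3s_0(1+\lambda^{L-2})\geq0$ on $\mathbb R$. This polynomial is palindromic of even degree, so it is enough to consider $|\lambda|\leq1$.

For $0\leq\lambda\leq1$, put $b_j=\frac12(\lambda^{j-1}+\lambda^{L-1-j})$ for $1\leq j\leq L-1$, and $b_0=b_1$. Both $s_j$ and $b_j$ are non-increasing functions of $\min(j,L-j)$. Chebyshev's sum inequality gives $\sum_{j=0}^{L-1}(s_j-1/L)b_j\geq0$, and so $P(\lambda)\geq-s_0$. For $-1\leq\lambda<0$, the partial sums of $\lambda^{j-1}$ lie in $[0,1]$. The coefficients of $P$ are bounded by $s_0$ and have total variation at most $2s_0$, so summation by parts gives $|P(\lambda)|\leq3s_0$. This proves the claim.

By \eqref{sos}, the sum on the right of \eqref{oned} is at least $-3s_0(c_1+c_{L-1})\geq-6\tau s_0$.
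\end{proof}

Since $\sum_yS(y)T(y)-\overline T=N^{-1}\sum_{p\neq0}\hat S(p)\hat T(p)$, the two propositions together give
\begin{equation}\label{twosided}
-16\tau\Big(\frac1L+\frac1W\Big)\leq\sum_yS(y)T(y)-\overline T\leq\eta Z .
\end{equation}

\section{The Hermitian case: proofs}\label{se:herm}
\subsection{Compactness and the trace equation}
For $t\in\C^{2k\times2k}$ with eigenvalues $t_a$, put
\[
\mathcal F_t(H)=\prod_{a=1}^{2k}\det(iH+t_a/N),\qquad Z(t)=\E\mathcal F_t,\qquad f_N(t)=\frac{Z(t)}{Z(0)} .
\]
Then $R_N(\vec\xi\,)=f_N(-i\,\mathrm{diag}(\vec\xi\,))$, and $f_N$ is a polynomial that is invariant under conjugation. Since $N$ is even, $\mathcal F_{s\sigma}=\det(H^2+s^2/N^2)^k$. In particular $Z(0)=\E(\det(H)^{2k})$, and
\begin{equation}\label{dom}
|\mathcal F_t|\leq\mathcal F_{s\sigma}\qquad\text{if $t$ is Hermitian and }\max_a|t_a|\leq s .
\end{equation}

By \eqref{dualH}, $Z(t)=\E\prod_xw_t(X_x)$ with $w_t(X)=\det(X+t/N)$. For Hermitian $t$ this weight is real, so Section \ref{se:rp} applies. Let $T_{t,e}$ be the corresponding function \eqref{T}. Differentiation in $t$ acts on $\mathcal W$ as $N^{-1}\sum_x\partial_{x,e}$, and therefore
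\begin{equation}\label{Tbar}
\overline{T}_{t,e}=\partial_e^2Z(t).
\end{equation}
We denote by $\D$ the matrix of derivatives $\D_{ab}=\partial/\partial t_{ba}$, and by $\D_x$ the same matrix in the variable $X_x$.

\begin{lemma}\label{lem:apriori}
For $t$ in a compact subset of $\C^{2k\times 2k}$ we have $|Z(t)|\leq CZ(0)$, with $C$ independent of $L$, $W$ and $\nu$. The bound persists if $w_t$ is replaced, at one or two sites, by polynomials of bounded degree and coefficients. In particular $|T_{t,e}(y)|\leq CZ(0)$.
\end{lemma}
\begin{proof}
Write $w_t=w_0+(q'+iq'')/N$, where $q'$ and $q''$ are real polynomials of bounded degree and coefficients. Expand the product, and use \eqref{chess} and Lemma \ref{lem:norm}(a). With $j\leq2$ replaced sites, we get the bound $C^j(\|w_0\|+C/N)^{N-j}$. This suffices, because $\|w_0\|=Z(0)^{1/N}\geq e^{-k}$ by Lemma \ref{lem:per}.
\end{proof}

By Montel's theorem, it is enough to identify each locally uniform subsequential limit $f$ of $f_N$. Such an $f$ is entire and conjugation invariant, and $f(0)=1$. In all the regimes below $L/W\to\infty$. When $\eta\to\infty$ this follows from \eqref{eta}.

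\begin{lemma}\label{lem:trace}
If $L/W\to\infty$, then $(\Tr\D)f=0$.
\end{lemma}
\begin{proof}
Put $\kappa=NS(0)=\sum_p\hat S(p)$. By \eqref{Shat}, $\kappa\geq\frac12\#\{p:W^2\eps(p)\leq1\}\to\infty$. Let $\mathcal A=\kappa^{-1}\Tr H$. For real $\xi$, shifting the diagonal entries of $H$ by $\xi/N$ gives
\[
Z(t+i\xi I)=\E\left(\mathcal F_t\,e^{\xi\mathcal A-\xi^2/(2\kappa)}\right).
\]
Differentiate twice at $\xi=0$ and $t=s\sigma$, with $s>0$. Then use \eqref{Tbar} with $e=I/\sqrt{2k}$, and the first bound in Proposition \ref{prop:lower}:
\[
\E(\mathcal F_{s\sigma}\mathcal A^2)=\frac{Z(s\sigma)}\kappa-(\Tr\D)^2Z(s\sigma)\leq C\Big(\frac1\kappa+\frac1L\Big)Z(0).
\]
For Hermitian $t$, differentiate once and use \eqref{dom} with $s$ large enough:
\[
|(\Tr\D)Z(t)|^2=|\E(\mathcal F_t\mathcal A)|^2\leq Z(s\sigma)\,\E(\mathcal F_{s\sigma}\mathcal A^2)=o(Z(0)^2).
\]
So $(\Tr\D)f$ vanishes on Hermitian matrices, and hence everywhere.
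\end{proof}

The dual weight by itself does not prefer any signature of the matrix $X$. This lemma is what selects the balanced signature $\sigma$.

\subsection{The ordered regime}\label{se:ordered}
\begin{proof}[Proof of Theorem \ref{th:main}(i)]
Let $t$ be Hermitian. Cramer's rule gives the matrix identity $(X_0+t/N)\,\D_0\mathcal W=\mathcal W I$. Take expectations and integrate by parts in $X_0$. By translation invariance $\E(\D_0\mathcal W)=\D Z(t)$, so
\begin{equation}\label{SD}
\sum_yS(y)\,\E(\D_y\D_0\mathcal W)=Z(t)I-\frac1N\,t\,\D Z(t).
\end{equation}
The bilinear form
\[
(e,e')\mapsto\sum_yS(y)\,\E(\partial_{y,e}\partial_{0,e'}\mathcal W)-\partial_e\partial_{e'}Z(t)
\]
is symmetric, by translation invariance and because $S$ is even. For unit vectors $e=e'$ it is bounded by \eqref{twosided}, \eqref{Tbar} and Lemma \ref{lem:apriori}. By polarization, \eqref{SD} becomes
\begin{equation}\label{approxPDE}
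\D^2f_N(t)=f_N(t)I+O\Big(\eta+\frac1W+\frac1L\Big),
\end{equation}
where $\D^2$ is the matrix square. We have used Cauchy's estimate to bound $\D f_N$. Now $\eta\to0$ forces $W\to\infty$. Hence
\begin{equation}\label{PDE}
\D^2f=fI,\qquad(\Tr\D)f=0,
\end{equation}
first for Hermitian $t$ and then for all $t$.

These equations determine $f$. For a polynomial $P$ in the entries of a matrix $X$, put $\mathcal M(P)=(P(\D)f)(0)$. By \eqref{PDE}, $\mathcal M$ vanishes on the ideal generated by $\Tr X$ and the entries of $X^2-I$. By invariance of $f$, we have $\mathcal M(P)=\mathcal M(P^\natural)$, where $P^\natural(X)=\int P(UXU^\dagger)d\mu(U)$. The invariant polynomial $P^\natural$ is a polynomial in the traces $\Tr X^j$, and $\Tr X^j\equiv\Tr\sigma^j$ modulo the ideal. Therefore $\mathcal M(P)=P^\natural(\sigma)$.

Taking $P(X)=(\Tr(tX))^r/r!$ and summing over $r$ gives $f(t)=\int e^{\Tr(tU\sigma U^\dagger)}d\mu(U)$. As $-\sigma$ is conjugate to $\sigma$, this is \eqref{Fk}.
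\end{proof}

\subsection{The disordered regime}\label{se:disordered}
For the rest of this section $k=1$. By Lemma \ref{lem:trace} and invariance, the restriction of $f$ to Hermitian matrices is a radial function of the traceless part of $t$. That part lies in $\mathbb R^3$ and has length $r=|t_1-t_2|/\sqrt2$.

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Fix $s>0$ and let $t=s\sigma$. Write $\psi_x=(X_x)_{12}$, and let $\alpha_x$ and $-\beta_x$ be the diagonal entries of $X_x$. The fields $\alpha,\beta,\psi$ are independent, and $\alpha$ and $\beta$ have the same law. Since $N$ is even,
\[
\mathcal W=\prod_x\left((\alpha_x+s/N)(\beta_x+s/N)+|\psi_x|^2\right),
\]
and so
\[
\E(\mathcal W\mid\psi)=\sum_{B\subset\Lambda}\Big(\E\prod_{x\in B}(\alpha_x+s/N)\Big)^2\prod_{x\notin B}|\psi_x|^2 .
\]
Thus $\langle F\rangle=\E(F(\psi)\mathcal W)/Z(t)$ is the expectation for a probability measure. Its density is $e^{-\mathcal H}$ times a function of the moduli $|\psi_x|$, where $\mathcal H=\sum_{x,y}S^{-1}(x-y)\overline{\psi_x}\psi_y$. Since $Z(t)\geq Z(0)$, Lemma \ref{lem:apriori} gives $\langle|\psi_x|^4\rangle\leq C$.

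We can now use Mermin's argument \cite{Mer}. For $a:\Lambda\to\mathbb R$ let $\delta_a=\sum_xa_x\,\partial/\partial(\arg\psi_x)$. Integration by parts in the phases gives $\langle\delta_aF\rangle=\langle F\delta_a\mathcal H\rangle$. The off-diagonal entries of $S^{-1}$ are non-positive and its rows sum to $1$, so by \eqref{Shat}
\[
\langle(\delta_a\mathcal H)^2\rangle=\langle\delta_a^2\mathcal H\rangle\leq C\sum_{x,y}|S^{-1}(x-y)|(a_x-a_y)^2=2C\,a\cdot(S^{-1}-1)a\leq2CW^2\,a\cdot(-\Delta a).
\]
For $F=\psi_0\overline{\psi_y}$ we have $\delta_aF=i(a_0-a_y)F$. By Cauchy--Schwarz,
\[
|\langle\psi_0\overline{\psi_y}\rangle|^2\leq\frac{CW^2}{\mathcal R(y)},\qquad \mathcal R(y)=\sup_a\frac{(a_0-a_y)^2}{a\cdot(-\Delta a)} .
\]
The effective resistance $\mathcal R(y)$ is at least $c|y|$ for $d=1$ and at least $c\log|y|$ for $d=2$, with $|y|$ the distance on the torus.

If $\eta\to\infty$, then $d\leq2$, and by \eqref{eta} we have $\mathcal R(y)/W^2\to\infty$ outside a vanishing fraction of the sites. Gaussian integration by parts now gives
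\[
\D_{12}\D_{21}f_N(t)=f_N(t)\Big(\frac1N\sum_y\langle\psi_0\overline{\psi_y}\rangle-\frac1N\Big)\to0 .
\]
At diagonal $t$, the limit of the left side is $r^{-1}\partial_rf$. As $s>0$ was arbitrary, $f\equiv1$.
\end{proof}

\subsection{Fixed band width}\label{se:fixed}
The error in \eqref{approxPDE} no longer vanishes. We show that in the trace of \eqref{approxPDE} it is asymptotically a constant multiple of $f_N$. The dual weight is signed, but on the matrix side there is a probability measure, and there we can use concentration for almost every value of a coupling. This device is familiar from spin glass theory \cite{GG}.

\begin{proof}[Proof of Theorem \ref{th:fixed}]
Define $m_L^2=\frac12(\Tr\D^2)f_N(0)$. By \eqref{approxPDE} and \eqref{eta}, $m_L^2=1+O(1/W+1/L)$, with a constant depending only on $d$. This gives the stated bound on $m_L$ when $W_0$ is large. In the rest of the proof, constants may depend on $W$, $j$, $s$ and $t$, but not on $L$ or $\theta$.

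\emph{Step 1: concentration.} Let $\Pi$ be the transition matrix of simple random walk on $\Lambda$. Then
\begin{equation}\label{walk}
Y_\ell=(1-\zeta_\ell)\sum_{n\geq0}\zeta_\ell^n\,\Pi^n,\qquad \zeta_\ell=\frac{2d\ell^2}{1+2d\ell^2}.
\end{equation}
Put $\omega=1+\sum_j\theta_j\leq2$, $\tilde S=\omega S$ and $\tilde H=\sqrt\omega H$. Fix $j$, and let $\rho_{xy}=Y_{\ell_j}(x-y)/\tilde S(x-y)$. We have $\tilde S\geq Y_W$ entrywise, and $\Pi^n(y)=0$ for $n<|y|$. So \eqref{walk} gives $\rho_{xy}\leq C(\zeta_{\ell_j}/\zeta_W)^{|x-y|}$, and hence $\sum_{x,y}(\rho_{xy}+\rho_{xy}^2)\leq CN$.

Set $g_{xy}=\tilde H_{xy}/\tilde S(x-y)^{1/2}$. The first two $\theta_j$-derivatives of the logarithm of the density of $\tilde H$ are
\[
\Xi=\frac12\sum_{x,y}\rho_{xy}(|g_{xy}|^2-1),\qquad \Xi'=\frac12\sum_{x,y}\rho_{xy}^2(1-2|g_{xy}|^2).
\]
For $s\in\mathbb N$, let $\E_s$ be the expectation tilted by $\det(\tilde H^2+s^2/N^2)$, with normalizing constant $\tilde Z_s$. Given the other entries, this weight is a non-negative polynomial of degree at most four in the real and imaginary parts of $g_{xy}$. On that finite-dimensional space of polynomials, the norms $\E(|P||g_{xy}|^2)$ and $\E|P|$ are equivalent. Therefore $\E_s|g_{xy}|^2\leq C$, and $|\E_s\Xi|+|\E_s\Xi'|\leq CN$. Moreover
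\[
\partial_{\theta_j}\log\tilde Z_s=\E_s\Xi,\qquad \partial_{\theta_j}^2\log\tilde Z_s=\mathrm{Var}_s(\Xi)+\E_s\Xi' .
\]
It follows that $\int\mathrm{Var}_s(\Xi/N)\,d\theta_j\leq C/N$, which is summable over $L$. Thus, for almost every $\theta$, $\mathrm{Var}_s(\Xi/N)\to0$ for all $j$ and $s$. Fix such a $\theta$.

\emph{Step 2: transfer to the dual model.} Let $t$ be Hermitian, and let $\mathcal T_t$ be the sum of $T_{t,e}$ over an orthonormal basis of vectors $e$. The quantity $\E(\mathcal F_t\Xi)$ is the derivative of $Z(t)$ as $S$ moves in the direction $Y_{\ell_j}/\omega$. Computing this derivative on the right side of \eqref{dualH} gives
\[
\E(\mathcal F_t\,\Xi)=\frac N{2\omega}\sum_yY_{\ell_j}(y)\mathcal T_t(y).
\]
Choose $s\geq\sqrt2\max_a|t_a|$ and put $b=\E_s(\Xi/N)$. The weight defining $\E_s$ is proportional to $\mathcal F_{s\sigma/\sqrt\omega}$. By \eqref{dom} and Lemma \ref{lem:apriori},
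\[
|\E(\mathcal F_t\,\Xi/N)-bZ(t)|\leq Z(s\sigma/\sqrt\omega)\,\mathrm{Var}_s(\Xi/N)^{1/2}=o(Z(0)).
\]
The same bound holds at $t=0$, with the same $b$. Eliminating $b$, we find that the uniformly bounded functions $u=(\mathcal T_t-f_N(t)\mathcal T_0)/Z(0)$ satisfy
\begin{equation}\label{Yu}
\sum_yY_\ell(y)u(y)\to0,\qquad L\to\infty,
\end{equation}
for $\ell=\ell_1,\ell_2,\ldots$. The power series $\sum_n\zeta^n(\Pi^nu)(0)$ has uniformly bounded coefficients, and the points $\zeta_{\ell_j}$ accumulate inside the unit disc. By \eqref{walk} and Vitali's theorem, \eqref{Yu} holds for every $\ell>0$.

\emph{Step 3: the constant mode.} For $T=T_{t,e}$, Propositions \ref{prop:IR} and \ref{prop:lower} and Lemma \ref{lem:apriori} give
\[
-C\Big(\frac1L+\frac1\ell\Big)\leq\frac{\sum_yY_\ell(y)T(y)-\overline T}{Z(0)}\leq\frac CN\sum_{p\neq0}\frac1{\eps(p)(1+\ell^2\eps(p))} .
\]
Here we used that $\hat S$ is bounded below at fixed $W$. Since $d\geq3$, both bounds tend to zero if we let $L\to\infty$ and then $\ell\to\infty$. With \eqref{Yu}, this shows that the average of $u$ tends to zero. By \eqref{Tbar}, that means
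\[
(\Tr\D^2)f_N(t)-2m_L^2f_N(t)\to0 .
\]
Along any subsequence on which $f_N\to f$ and $m_L\to m$, the limit $f$ is therefore a smooth radial eigenfunction of the Laplacian on $\mathbb R^3$, with eigenvalue $2m^2$ and $f(0)=1$. Hence
\[
f(t)=\frac{\sinh(\sqrt2\,mr)}{\sqrt2\,mr}=\frac{\sinh(m(t_1-t_2))}{m(t_1-t_2)} .
\]
This extends analytically to $t_a=-i\xi_a$, and the theorem follows.
\end{proof}

\section{The non-Hermitian case: proofs}\label{se:nonherm}
Here the unperturbed dual weight is non-negative, and both limits follow from one statement.

\begin{proposition}\label{prop:positive}
Let a compact group act orthogonally on $\mathcal E$. Let $w\geq0$ be an invariant polynomial such that $\log w$ is subharmonic and $w(\phi)e^{-|\phi|^2/2}$ attains its maximum $\gamma>0$ on exactly one orbit $\mathcal O$. Let $q_N$ be complex polynomials of bounded degree converging to $q$. If $N\to\infty$ and $\eta\to0$, then
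\[
\frac{\E\prod_x(w+q_N/N)(\phi_x)}{\E\prod_xw(\phi_x)}\to\int_{\mathcal O}e^{q/w}\,d\mu_{\mathcal O},
\]
where $\mu_{\mathcal O}$ is the invariant probability measure on $\mathcal O$.
\end{proposition}
\begin{proof}
Given $M$, each $\phi_x$ is an isotropic Gaussian vector centred at $M$. Jensen's inequality and subharmonicity give $\|w\|^N\geq\E(w(M)^N)$. By Laplace's method, $\liminf\|w\|\geq\gamma$.

Let $\langle\cdot\rangle$ be the expectation tilted by $\prod_xw(\phi_x)$. The ratio in the statement equals
\begin{equation}\label{subsets}
\sum_{B\subset\Lambda}N^{-|B|}\Big\langle\prod_{x\in B}\frac{q_N}w(\phi_x)\Big\rangle .
\end{equation}
Split $q_N$ into real and imaginary parts. By \eqref{chess} and Lemma \ref{lem:norm}(a), each bracket is at most $C^{|B|}$ in modulus. So it is enough to show, for each fixed $r$, that the bracket tends to $\int(q/w)^rd\mu_{\mathcal O}$ uniformly over $|B|=r$.

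Take a compact neighbourhood $\mathcal N$ of $\mathcal O$ on which $w>0$. Let $b(\phi)=(1+|\phi|)^{n_0}\mathbf 1_{\phi\notin\mathcal N}$, where $n_0$ bounds the degrees of $w$ and $q_N$. For small $a>0$ we still have $w+ab\leq\gamma e^{|\phi|^2/2}$. Then \eqref{chess} and Lemma \ref{lem:norm}(b) give
\[
\Big\langle\prod_{x\in B}\Big(1+\frac{ab}w(\phi_x)\Big)\Big\rangle\leq\Big(\frac{\|w+ab\|}{\|w\|}\Big)^r\leq1+o(1).
\]
All terms in the expansion of this product are non-negative. Hence
\begin{equation}\label{bad}
\Big\langle\prod_{x\in B'}\frac bw(\phi_x)\Big\rangle\to0\qquad\text{for every non-empty }B'\subset B,
\end{equation}
uniformly in $B$. Outside $\mathcal N$ the ratio $b/w$ is bounded below, and $\mathcal N$ can be arbitrarily small. So the law of $\phi_0$ concentrates on $\mathcal O$. Being invariant, it converges to $\mu_{\mathcal O}$.

Now fix $\mathcal N$, and let $g$ be a bounded Lipschitz function equal to $q/w$ on $\mathcal N$. Then $|q_N/w-g|\leq o(1)+Cb/w$. By \eqref{bad}, we may replace $q_N/w$ by $g$ in each bracket of \eqref{subsets}, with error $o(1)$. Proposition \ref{prop:IR} gives $\langle|\phi_x-M|^2\rangle\leq n\eta$, so $\langle|\phi_x-\phi_0|^2\rangle\leq4n\eta$ for every $x$. The bracket is therefore $\langle g(\phi_0)^r\rangle+o(1)$, which has the required limit.
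\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nonherm}]
Take $w(Q)=\det(|z|^2+QQ^\dagger)$, with $U(k)$ acting by left multiplication. By the Cauchy--Binet formula, $w$ is a sum of squared moduli of holomorphic polynomials, so $\log w$ is subharmonic. The function $(|z|^2+\lambda)e^{-\lambda}$ has its unique maximum at $\lambda=1-|z|^2$. Hence $\mathcal O=\sqrt{1-|z|^2}\,U(k)$.

For \eqref{nh1}, take $z=0$ and apply \eqref{dualG} with $A=u/\sqrt N$, $B=\overline v/\sqrt N$ and $s=0$. The weight at each site is the polynomial
\[
|\det Q|^2\det\left(I+N^{-1}Q^{-1}u\,(Q^\dagger)^{-1}\overline v\right)=w+q_N/N,
\]
and $q/w=\Tr(U^\dagger uU\overline v)$ at $Q=U$.

For \eqref{nh2}, apply \eqref{dualG} with $A=zI$, $B=\bar zI$, and $s/N$ in place of $s$. The weight is $\det(|z|^2+(Q+s/N)(Q^\dagger+s/N))$. On $\mathcal O$ we have $|z|^2+QQ^\dagger=I$, so $q/w=\Tr(s(Q+Q^\dagger))$ there.

In both cases Proposition \ref{prop:positive} gives the limit. It also applies when $u$, $v$ and $s$ run through convergent sequences, which gives the uniformity on compact sets.
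\end{proof}

\begin{thebibliography}{99}
\bibitem{Bis} M. Biskup, \emph{Reflection positivity and phase transitions in lattice spin models}, in Lecture Notes in Math. 1970, Springer, 2009.
\bibitem{BH} E. Br\'ezin and S. Hikami, \emph{Characteristic polynomials of random matrices}, Comm. Math. Phys. 214 (2000).
\bibitem{DS} A. Dea\~no and N. Simm, \emph{Characteristic polynomials of complex random matrices and Painlev\'e transcendents}, Int. Math. Res. Not. (2022); arXiv:1909.06334.
\bibitem{DPS} M. Disertori, H. Pinson and T. Spencer, \emph{Density of states for random band matrices}, Comm. Math. Phys. 232 (2002).
\bibitem{DSZ} M. Disertori, T. Spencer and M. R. Zirnbauer, \emph{Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model}, Comm. Math. Phys. 300 (2010).
\bibitem{DYYY3} S. Dubova, F. Yang, H.-T. Yau and J. Yin, \emph{Delocalization of non-mean-field random matrices in dimensions $d\geq3$}, arXiv:2507.20274.
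\bibitem{DYYY2} S. Dubova, K. Yang, H.-T. Yau and J. Yin, \emph{Delocalization of two-dimensional random band matrices}, arXiv:2503.07606.
\bibitem{FR} P. J. Forrester and E. M. Rains, \emph{Matrix averages relating to Ginibre ensembles}, J. Phys. A 42 (2009).
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, \emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. 62 (1978).
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. 50 (1976).
\bibitem{GG} S. Ghirlanda and F. Guerra, \emph{General properties of overlap probability distributions in disordered spin systems}, J. Phys. A 31 (1998).
\bibitem{Gr} J. Grela, \emph{Diffusion method in random matrix theory}, J. Phys. A 49 (2016).
\bibitem{LT} B. Lees and L. Taggi, \emph{Site monotonicity and uniform positivity for interacting random walks and the spin $O(N)$ model with arbitrary $N$}, Comm. Math. Phys. 376 (2020).
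\bibitem{LS} H. Leutwyler and A. Smilga, \emph{Spectrum of Dirac operator and role of winding number in QCD}, Phys. Rev. D 46 (1992).
\bibitem{Mer} N. D. Mermin, \emph{Absence of ordering in certain classical systems}, J. Math. Phys. 8 (1967).
\bibitem{NK} S. M. Nishigaki and A. Kamenev, \emph{Replica treatment of non-Hermitian disordered Hamiltonians}, J. Phys. A 35 (2002).
\bibitem{SaSe} M. Salmhofer and E. Seiler, \emph{Proof of chiral symmetry breaking in strongly coupled lattice gauge theory}, Comm. Math. Phys. 139 (1991).
\bibitem{SS17} M. Shcherbina and T. Shcherbina, \emph{Characteristic polynomials for 1D random band matrices from the localization side}, Comm. Math. Phys. 351 (2017).
\bibitem{SS25} M. Shcherbina and T. Shcherbina, \emph{Characteristic polynomials of non-Hermitian random band matrices}, preprint, 2025.
\bibitem{S14} T. Shcherbina, \emph{On the second mixed moment of the characteristic polynomials of 1D band matrices}, Comm. Math. Phys. 328 (2014).
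\bibitem{S20} T. Shcherbina, \emph{Characteristic polynomials for random band matrices near the threshold}, J. Stat. Phys. 179 (2020).
\bibitem{Sp} T. Spencer, \emph{SUSY statistical mechanics and random band matrices}, in Lecture Notes in Math. 2051, Springer, 2012; and \emph{Duality, statistical mechanics and random matrices}, in Current Developments in Mathematics 2012.
\bibitem{TW} C. A. Tracy and H. Widom, \emph{Fredholm determinants, differential equations and matrix models}, Comm. Math. Phys. 163 (1994).
\bibitem{YY} H.-T. Yau and J. Yin, \emph{Delocalization of one-dimensional random band matrices}, arXiv:2501.01718.
\end{thebibliography}

\end{document}
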